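\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{prop}[dfn]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[dfn]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\sM}{\mathsf M}
\newcommand{\sC}{\mathsf C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\title[Prescribing the entire spectrum by perforation]{Prescribing the entire Neumann or Robin spectrum by perforation, and flexibility of isospectral domains}
\author{Claude}
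\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every strictly increasing unbounded sequence which starts at zero, and whose gaps decay at a sufficiently fast polynomial rate, is exactly the Neumann spectrum of a bounded connected open set in $\R^d$, for any given $d\ge2$. An analogous result holds for Robin problems. The domains are obtained by removing a set of arbitrarily small area from an arbitrarily thin layer along the boundary of a given domain.

As an application, any two Lipschitz domains, of any dimensions $d\ge 2$, can be made exactly isospectral by arbitrarily small perforations. Almost every box, and almost every harmonic oscillator, of high dimension is isospectral to a bounded planar domain. There is also a planar domain whose heat trace is the Riemann zeta function.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}
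Let $\Omega_0\subset\R^d$, $d\ge2$, be a bounded connected open set with Lipschitz boundary, and let $\sigma\in L^\infty(\partial\Omega_0)$ be non-negative. For a relatively closed set $K\subset\Omega_0$ of measure zero, we consider on $\Omega=\Omega_0\setminus K$ the problem
\begin{equation}\label{eqn:problem}
\begin{cases}
-\Delta u=\lambda u&\text{in }\Omega,\\
\partial_{\mathbf n}u+\sigma u=0&\text{on }\partial\Omega_0,\\
\partial_{\mathbf n}u=0&\text{on both sides of }K.
\end{cases}
\end{equation}
Its spectrum is that of the operator associated with the form
\[
q(u,v)=\int_\Omega\nabla u\cdot\nabla v\,dx+\int_{\partial\Omega_0}\sigma uv\,dA,\qquad u,v\in H^1(\Omega).
\]
For $\sigma=0$ this is the usual Neumann Laplacian of the open set $\Omega$. For $\sigma\ne0$, we shall check that the trace on $\partial\Omega_0$ is defined for the sets $K$ that we construct.

Perforation can change a spectrum drastically. Lo \cite{lo} showed that each eigenvalue of a Schr\"odinger operator is the limit of the corresponding Robin eigenvalues of a family of perforated domains. Colin de Verdi\`ere \cite{cdv} showed that finitely many distinct Neumann eigenvalues can be prescribed exactly. In these results, the domain is chosen after one has decided how many eigenvalues to control. We address the question of whether a single domain can be given an entire prescribed spectrum.

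\subsection{Prescribing the entire spectrum}
Our main result is that this can be done for every sequence whose gaps are polynomially small. No regularity of the sequence is required, and there is no upper bound on its density.

\begin{thm}[Prescribed Neumann spectrum]\label{thm:neumann}
For each $d\ge2$ there is $A=A(d)>0$ with the following property. Let $0=t_0<t_1<t_2<\dots\to\infty$ satisfy
\begin{equation}\label{eqn:gaps}
t_{k+1}-t_k=O(t_k^{-A})\qquad\text{as }k\to\infty.
\end{equation}
Then, for every sufficiently small $v>0$, there is a bounded connected open set $\Omega\subset\R^d$ of volume $v$ whose Neumann Laplacian has compact resolvent, and whose eigenvalues, counted with multiplicity, are exactly $t_0,t_1,t_2,\dots$.
\end{thm}

This follows by scaling from a statement about small perturbations of a fixed Robin problem. Let $\lambda_*$ be the least positive eigenvalue of \eqref{eqn:problem} with $K=\varnothing$.

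\begin{thm}[Prescribed Robin spectrum by a small perforation]\label{thm:robin}
Let $\Omega_0$ and $\sigma$ be as above, and let $\kappa>0$. There is $c_0>0$ with the following property. Let $\cT\subset(0,\infty)$ have finitely many points in each bounded set, and suppose that
\begin{equation}\label{eqn:dense}
\cT\cap[\lambda,\lambda+c_0\lambda^{-A}]\ne\varnothing\qquad\text{for all }\lambda\ge\lambda_*/2.
\end{equation}
Then there is a relatively closed $K\subset\Omega_0$ such that
\begin{itemize}
\item $K$ lies within distance $\kappa$ of $\partial\Omega_0$, $\mathcal H^{d-1}(K)<\kappa$, and $\Omega_0\setminus K$ is connected;
\item problem \eqref{eqn:problem} has compact resolvent and simple spectrum, equal to $\cT$ if $\sigma\neq0$ and to $\{0\}\cup\cT$ if $\sigma=0$.
\end{itemize}
\end{thm}

\begin{rmk}
Some hypothesis of this kind is necessary, because $\Omega$ contains a ball. Test functions $\chi(x)\cos(\sqrt\lambda x_1)$ supported in the ball force $t_{k+1}-t_k=O(\sqrt{t_k})$. Comparison with the Dirichlet problem on the ball forces $t_k=O(k^{2/d})$, so no exponent $A<\frac d2-1$ is possible. Our exponent is much larger than this, and we do not determine the best one. In particular, we do not treat sequences obeying Weyl's law in dimension $d$, and the domains that we obtain are not Lipschitz. Nor do we treat multiple eigenvalues, which in the plane are subject to further restrictions; see \cite{clz}.
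\end{rmk}

\subsection{Flexibility of isospectral domains}
The flexibility results of \cite{bn,gkl,lo} exhibit very different objects whose spectra are close. Theorem~\ref{thm:robin} gives very different objects whose spectra are equal.

\begin{cor}[Any two domains are almost isospectral ones]\label{cor:two}
Let $\Omega_1,\dots,\Omega_m$ be bounded connected Lipschitz domains, of possibly different dimensions $d_j\ge2$. Give them bounded non-negative Robin parameters which are either all zero or all non-zero. For every $\kappa>0$ there are relatively closed $K_j\subset\Omega_j$, within distance $\kappa$ of $\partial\Omega_j$ and with $\mathcal H^{d_j-1}(K_j)<\kappa$, such that the domains $\Omega_j\setminus K_j$ are connected and the problems \eqref{eqn:problem} on them all have the same discrete spectrum.
\end{cor}

Thus, among bounded domains with discrete Neumann spectrum, the spectrum determines neither the dimension nor the volume. This remains so if one of the two domains is a box.

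\begin{cor}[Spectra of planar domains]\label{cor:examples}
Let $n\ge10A(2)+15$. For almost every $w\in(0,\infty)^n$, each of the following is, with multiplicities, the Neumann spectrum of a bounded connected planar domain:
\begin{enumerate}[(i)]
\item the Neumann spectrum of the box $\prod_{j=1}^n(0,\pi w_j^{-1/2})$;
\item the spectrum of the Schr\"odinger operator $-\Delta+\sum_j(\frac14w_j^2x_j^2-\frac12w_j)$ on $\R^n$.
\end{enumerate}
Moreover, in every dimension $d\ge2$ there are uncountably many non-congruent bounded connected open sets with Neumann spectrum $\log1,\log2,\log3,\dots$. Their heat trace is $\zeta(t)$ for $t>1$.
\end{cor}

Part (ii) gives Schr\"odinger spectra which are attained by a perforated domain, and not only approached as in \cite{lo}.

\subsection{Background in prescribing spectra}
Colin de Verdi\`ere \cite{cdv} prescribed finite parts of the spectra of closed manifolds, Schr\"odinger operators and Neumann problems. Lohkamp \cite{lohkamp} showed that the volume of a closed manifold can be prescribed at the same time. Hempel, Seco and Simon \cite{hss} prescribed the essential spectrum of the Neumann Laplacian of a bounded domain. Hempel, Kriecherbauer and Plankensteiner \cite{hkp} also controlled discrete eigenvalues, in a bounded part of the spectrum. See \cite{bk} for a survey. The isospectral planar domains of Gordon, Webb and Wolpert \cite{gww} come from an algebraic construction and have equal areas. We know of no earlier result prescribing all the eigenvalues of the Laplacian on a domain in dimension at least two.

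Several of our ingredients are borrowed. Small cavities with narrow openings are a classical means of creating an eigenvalue; screens with small apertures are used, for instance, in \cite{khr}. The passage from approximate to exact eigenvalues by transversality comes from \cite{cdv}. We also use Rellich's identity and an estimate of Minami \cite{minami} from the theory of random operators.

The difficulty specific to our problem is that every open set comes with infinitely many eigenvalues of its own, and so does every cavity that is added to it. All of these have to be moved onto the target.

\subsection{Plan of the paper}
Section~\ref{sec:notation} fixes notation and recalls some standard results. In Section~\ref{sec:construction} we describe the construction, establish the estimates it requires, and prove Theorems~\ref{thm:neumann} and~\ref{thm:robin}. The corollaries are proved in Section~\ref{sec:iso}.

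\section{Notation and conventions}\label{sec:notation}
Functions are real-valued. We write $\ip\cdot\cdot$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Omega_0)$, and put $q(u)=q(u,u)$ and $\|u\|_q^2=q(u)+\|u\|^2$.

\subsection{Resonators and configurations}
The \emph{resonator} with centre $x$, radius $\eps$ and aperture $\vartheta\in(0,\pi/4]$ is
\[
F=\{x+\eps\omega:\ |\omega|=1,\ |\omega_1|\le\cos\vartheta\}.
\]
It is a sphere with two antipodal caps removed. Its \emph{parameters} are $\log\eps$ and the coordinates of $x$. The aperture of a resonator is never changed once it has been chosen.

A \emph{configuration} is a finite family of resonators whose spheres are disjoint and whose closed balls lie in $\Omega_0$. The balls may be nested. We write $K$ both for the family and for its union, and $\Sigma_K$ for the union of $\partial\Omega_0$ and the full spheres. The set $\Omega_K=\Omega_0\setminus K$ is connected, and \eqref{eqn:problem} has eigenvalues $\lambda_1(K)\le\lambda_2(K)\le\dots\to\infty$. Zero is an eigenvalue only if $\sigma=0$, and it is then simple.

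A configuration is \emph{$h$-regular} if all radii are at least $h$, and the spheres are at distance at least $h$ from each other and from $\partial\Omega_0$. Apertures may be arbitrarily small.

\subsection{Asymptotic notation}
Throughout, $h\le h_0$, where $h_0$ is small depending on $\Omega_0$, $\sigma$ and $\kappa$, but not on $\cT$. The letter $C$ denotes constants independent of $h$. We write
\[
X\lesssim Y\quad\text{or}\quad X=\cO(Y)\qquad\text{if}\qquad |X|\le h^{-M}Y,
\]
with an exponent $M$ depending only on $d$. Thus $X\gtrsim1$ means that $X$ is at least a fixed power of $h$.

New resonators will have radius comparable to $\eps=h^{M_0}$, where $M_0=M_0(d)$ is chosen last. \emph{The exponents implicit in $\lesssim$ and $\cO$ never depend on $M_0$.} A quantity $\cO(\eps^\theta)$ with $\theta>0$ can therefore be made smaller than any given power of $h$. All matrices will have size $\lesssim1$, so the choice of matrix norm is immaterial.

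\subsection{Standard results}\label{ssec:standard}
\subsubsection*{Filling a ball}
Let $B=B(x,\eps)$ and $N=B(x,2\eps)\setminus\overline B$. By scaling a fixed extension operator which preserves constants, every $v\in H^1(N)$ has an extension $\tilde v\in H^1(B(x,2\eps))$ with
\begin{equation}\label{eqn:fill}
\|\nabla\tilde v\|_{L^2(B)}\le C\|\nabla v\|_{L^2(N)},\qquad
\|\tilde v\|_{L^2(B)}\le C\big(\|v\|_{L^2(N)}+\eps\|\nabla v\|_{L^2(N)}\big).
\end{equation}

\subsubsection*{Moving resonators}
Let $K$ be $h$-regular, and let $K(\tau)$ be obtained by changing its parameters by $\tau$, with $|\tau|_\infty\le h^3$. Cutting off the corresponding similarities near each sphere gives a diffeomorphism $\Phi:\Omega_K\to\Omega_{K(\tau)}$, equal to the identity near $\partial\Omega_0$, with $|D\Phi-I|\le C|\tau|_\infty/h$. Hence
\begin{equation}\label{eqn:move}
|\lambda_j(K(\tau))-\lambda_j(K)|\le Ch^{-1}|\tau|_\infty\,\lambda_j(K).
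\end{equation}
The cut-off may also be made within any distance $\gtrsim1$ of the spheres, provided that $|\tau|$ is at most a sufficiently high power of $h$. The pulled-back forms then have first and second $\tau$-derivatives $\lesssim1$ relative to $\|\cdot\|_q$. Consider a simple eigenvalue which is $\lesssim1$ and at distance $\gtrsim1$ from the rest of the spectrum. By perturbation theory \cite[Chapter VII]{kato}, its first and second derivatives are $\lesssim1$, and its pulled-back eigenfunction has first derivatives $\lesssim1$ in $\|\cdot\|_q$.

If $\lambda$ is any simple eigenvalue, with normalised eigenfunction $u$, its derivative with respect to a parameter is $D_X^\lambda(u,u)$, where
\begin{equation}\label{eqn:hadamard}
D^\lambda_X(u,v)=\int\Big[(\dv X)(\nabla u\cdot\nabla v-\lambda uv)-\nabla u\cdot(DX+DX^T)\nabla v\Big]dx.
\end{equation}
Here $X\in C_c^\infty(\Omega_0;\R^d)$ is any field which generates the motion near the moving sphere and vanishes near the other spheres.

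\subsubsection*{Inverse functions}
Let $G$ be $C^1$ on $\{|\xi|\le R\}$, and let $J$ be an invertible matrix. Suppose that $\|J^{-1}(DG-J)\|\le\frac12$ throughout, and that $|J^{-1}(G(0)-t)|\le R/2$. By the contraction principle, there is $\xi$ with
\begin{equation}\label{eqn:ift}
G(\xi)=t,\qquad|\xi|\le2|J^{-1}(G(0)-t)|,\qquad\|DG(\xi)^{-1}\|\le2\|J^{-1}\|.
\end{equation}

\begin{prop}[Minami's estimate; \cite{minami}, see also \cite{gv}]\label{prop:minami}
Let $\sM$ be a real symmetric matrix whose diagonal entries with indices $i\ne j$ are independent random variables with densities at most $\varrho$, all other entries being fixed. For $\operatorname{Im}z>0$, the principal $\{i,j\}$-minor of $\operatorname{Im}(\sM-z)^{-1}$ has expectation at most $\pi^2\varrho^2$.
\end{prop}

\section{Controlled perforation}\label{sec:construction}
\subsection{Heuristics}
Suppose that $a$ is a simple eigenvalue with eigenfunction $\phi$. Insert at $x$ a resonator enclosing a small volume $b^2$, with its own frequency $e$ close to $a$. Then $a$ is replaced by the two eigenvalues of approximately
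\[
\begin{pmatrix}a&-ba\phi(x)\\-ba\phi(x)&e\end{pmatrix},
\]
while distant eigenvalues move by a quantity of order $b^2$. By choosing $b$ and $e$, we can place these two eigenvalues on points of $\cT$ on either side of $a$. The radius and the position of the resonator give two parameters with which to keep them there.

This requires $a$ to be well separated from its neighbours, which we arrange beforehand by inserting resonators with random frequencies. It also requires $\phi(x)$ not to be too small at some $x$ near the existing boundary, since resonators accumulating everywhere would leave no open set. Each of these operations replaces the smallest length $h$ of the configuration by a fixed power of $h$, and this is why a polynomial hypothesis on the gaps suffices. The unused points of $\cT$ are supplied later, by resonators with those frequencies.

\subsection{The construction}
\begin{dfn}[Tuned configurations]
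Let $h\le\Lambda\le1/(4h)$. A configuration $K$ is \emph{tuned up to $\Lambda$ at scale $h$} if the following hold.
\begin{enumerate}[(i)]
\item $K$ is $h$-regular.
\item Its eigenvalues in $(0,\Lambda+h]$ are simple and form a set $T\subset\cT\cap(0,\Lambda]$, and the points of $T\cup\{0\}$ are at least $h$ apart. We call $T$ the \emph{installed set}.
\item There is a choice of $\#T$ parameters, the \emph{controls}, with respect to which the Jacobian $J$ of these eigenvalues satisfies $\|J^{-1}\|\le1/h$.
\end{enumerate}
\end{dfn}

\begin{dfn}[Refinements]\label{dfn:refine}
An \emph{$h$-refinement} of $K$ is obtained by changing the parameters of $K$ by at most $h^{10}$, and adding resonators with centres $x_i$ and radii $\eps_i$ such that
\[
\dist(x_i,\partial\Omega_K)\le2h^3,\qquad\eps_i\le h^{10},\qquad\sum_i\eps_i^{d-1}\le h.
\]
The balls $B(x_i,10\eps_i)$ must be disjoint from each other, from $\partial\Omega_0$, and from the moved spheres of $K$.
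\end{dfn}

We shall apply the following two propositions alternately. The exponents $M_1,M_2,M_3\ge10$ depend only on $d$.

\begin{prop}[Separating the next eigenvalues]\label{prop:separate}
Let $K$ be tuned up to $\Lambda$ at scale $h$, and put $h'=h^{M_1}$. There are $\Lambda'\in[1/(2h),1/h]$ and an $h$-refinement of $K$ with the following properties. It is tuned up to $\Lambda$ at scale $h'$, with the same installed set. Its eigenvalues in $(\Lambda,\Lambda'+h']$ are simple, at least $h'$ apart, and at most $\Lambda'$.
\end{prop}

\begin{prop}[Moving them onto the target]\label{prop:steer}
Let $K$ be tuned up to $\Lambda$ at scale $h$, and let $\Lambda\le\Lambda'\le1/h$. Suppose that the eigenvalues of $K$ in $(\Lambda,\Lambda'+h]$ are simple, at least $h$ apart, and at most $\Lambda'$. Suppose also that $\cT$ meets every closed interval of length $h^{M_2}$ in $[\Lambda,\infty)$.

Then some $h$-refinement of $K$ is tuned up to $\Lambda'+h/2$ at scale $h^{M_3}$. Its installed set contains that of $K$, as well as every $t\in\cT\cap(0,\Lambda]$ which is at distance at least $h$ from $0$ and from $\cT\setminus\{t\}$.
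\end{prop}

\subsection{Analytic properties of perforated domains}
In this subsection $K$ is any $(h/2)$-regular configuration.

\begin{lem}[Boundary layers and counting]\label{lem:layer}
For $\delta<h/8$ and $u\in H^1(\Omega_K)$,
\[
\int_{\{\dist(x,\Sigma_K)<\delta\}}u^2\lesssim\delta\|u\|_q^2.
\]
The number of eigenvalues of $K$ not exceeding $h^{-2}$ is $\lesssim1$.
\end{lem}
\begin{proof}
The one-sided collars of width $h/4$ of the spheres and of $\partial\Omega_0$ are disjoint and contain no part of $K$. The first claim follows from the one-dimensional bound of $L^\infty$ by $H^1$, applied across these collars. For $\partial\Omega_0$ we apply it in Lipschitz charts, after multiplying $u$ by a cut-off supported in the collar.

Choose a power $\delta\le h^4$ of $h$ so that the layer carries at most $\frac14$ of $\|u\|^2$ whenever $q(u)\le h^{-2}\|u\|^2$. Cover the rest of $\Omega_0$ by $\lesssim1$ non-overlapping cubes of diameter $\delta/2$ which miss $\Sigma_K$. By Poincar\'e's inequality, no such $u\ne0$ has mean zero on every cube. This bounds the dimension of the spectral subspace.
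\end{proof}

\begin{lem}[Observation near the boundary]\label{lem:observe}
There is a power $\rho$ of $h$ with the following property. Let $u$, with $\|u\|=1$, be a combination of eigenfunctions whose eigenvalues lie in a subinterval of $[0,h^{-2}]$ of length at most $\rho$. Then $|u|\ge\rho$ on some ball of radius $\rho$ contained in
\[
U=\{x\in\Omega_0:\ \dist(x,\partial\Omega_K)<h^3,\ \dist(x,\Sigma_K)\ge\rho\}.
\]
If $u$ is an eigenfunction with eigenvalue at least $h$, we may also require that $|\partial_lu|\ge\rho$ on this ball for some $l$.
\end{lem}
\begin{proof}
For $v\in C_c^\infty(\Omega_0)$ and $E\in\R$, Rellich's identity reads
\[
\int(\Delta v+Ev)\Big(x\cdot\nabla v+\frac d2v\Big)=-\int|\nabla v|^2.
\]
Together with Poincar\'e's inequality, it gives $\|v\|\le C\|(\Delta+E)v\|$, with $C$ depending only on $\Omega_0$.

Take $\delta$ as in the previous proof. Let $\chi\in C_c^\infty(\Omega_K)$ take values in $[0,1]$, vanish within $\delta/2$ of $\partial\Omega_K$, equal $1$ beyond distance $\delta$, and have $C^2$ norm $\lesssim1$. Then $\|\chi u\|\ge\frac12$. For $E$ in the given interval, $\|(\Delta+E)u\|\le\rho$. Taking $v=\chi u$, we find that $|u|+|\nabla u|\gtrsim1$ at some point whose distance from $\partial\Omega_K$ is in $[\delta/2,\delta]$. The implicit exponent does not depend on $\rho$.

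By interior estimates and Lemma~\ref{lem:layer}, the $C^2$ norm of $u$ is $\lesssim1$ at distance at least $\delta/4$ from $\partial\Omega_K$. Hence $|u|\gtrsim1$ on a nearby ball of radius $\gtrsim1$. This ball meets at most one sphere, so it contains a ball of comparable radius at a comparable distance from $\Sigma_K$.

If $-\Delta u=au$ with $a\ge h$, apply the divergence theorem on the concentric ball of half the radius. It gives a point at which $|\nabla u|\gtrsim1$, and we shrink to a ball about that point. Finally, take $\rho$ smaller than all the lower bounds obtained.
\end{proof}

Fix an integer $n_0\lesssim1$ exceeding $h^{-2}$ plus the number of eigenvalues in $[0,h^{-2}]$. Give the point $10r(k_1,\dots,k_d)$ of the lattice $10r\Z^d$ the \emph{colour} $k_1\bmod n_0$. We choose the power $r\le h^2\rho$ of $h$ so small that every ball of radius $\rho$ contains lattice points of all colours. Lattice points in $U$ are called \emph{sites}. By Lemma~\ref{lem:observe} applied to the first eigenfunction, there are sites of every colour.

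We now add to $K$ resonators $F_i$ with centres $x_i$ and radii $\eps_i\in[\eps/2,3\eps]$, where $\eps=h^{M_0}\le r^2$. We assume that the balls $B(x_i,4r)\subset\Omega_0$ are disjoint and at distance at least $\rho/2$ from $\Sigma_K$. There are then $\lesssim1$ new resonators. Call the resulting configuration $K'$, and put
\[
B_i=B(x_i,\eps_i),\qquad b_i=|B_i|^{1/2},\qquad b=|B(0,\eps)|^{1/2},\qquad\eta=b\eps^{1/3}.
\]
Note that $b^2\lesssim\eta$. For $v\in H^1(\Omega_{K'})$, let $\tilde v\in H^1(\Omega_K)$ be obtained by filling every $B_i$ as in \eqref{eqn:fill}. Let $[v]$ be the inner trace of $v$ on $\partial B_i$ minus its outer trace. For $f$ smooth near $\overline{B_i}$, define
\begin{equation}\label{eqn:ell}
\ell_i(f,v)=\int_{\partial B_i}\partial_\nu f\,[v]\,dA=\int_{B_i}\big(\nabla f\cdot\nabla(v-\tilde v)+(v-\tilde v)\Delta f\big)dx,
\end{equation}
where $\nu$ points out of $B_i$. Then
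\begin{equation}\label{eqn:ellbound}
|\ell_i(f,v)|\lesssim b\|f\|_{C^2}\|v\|_q.
\end{equation}

The \emph{frequency} $e_i$ of $F_i$ is the least eigenvalue of the Laplacian on $B(x_i,r)\setminus F_i$, with Neumann conditions on $F_i$ and Dirichlet conditions on $\partial B(x_i,r)$. Let $\psi_i\ge0$ be the normalised eigenfunction, extended by zero. Since the least eigenvalue is simple, $\psi_i$ is even about $x_i$.

\begin{lem}[A single resonator]\label{lem:one}
Every frequency in $[h/2,2/h]$ is attained for some aperture. If $e_i$ lies in this interval, then
\begin{gather}
\|\psi_i\|_{L^1}\lesssim b,\qquad\|\psi_i-b_i^{-1}\mathbf 1_{B_i}\|\lesssim\eps^{1/3},\label{eqn:conc}\\
|q(\psi_i,v)-e_i\ip{\psi_i}v|\lesssim b\|v\|_q\qquad(v\in H^1(\Omega_{K'})),\label{eqn:respsi}\\
\ell_i(f,\psi_i)=b_i\Delta f(x_i)+\cO(\eta\|f\|_{C^3}).\label{eqn:coupling}
\end{gather}
\end{lem}
\begin{proof}
We drop the index $i$ and take $x_i=0$. The frequency is continuous in $\vartheta$, since nearby apertures are related by diffeomorphisms close to the identity. It tends to $0$ with $\vartheta$: as points have zero capacity, we may test with $\mathbf 1_B$ cut off near the two caps.

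For $u$ vanishing on $\partial B(0,r)$, radial integration by parts gives $\|u\|_{L^2(B(0,r)\setminus B)}\le r\|\nabla u\|$. When $\vartheta=\pi/4$, the scaled Poincar\'e inequality on the connected set $B(0,2\eps_i)\setminus F$ extends this to $\|u\|\le Cr\|\nabla u\|$. The frequency then exceeds $2/h$. This proves the first claim.

Test the equation for $\psi$ with $f_0=r^2-|x|^2$ and integrate by parts:
\[
2d\int\psi+\ell(f_0,\psi)=e\int\psi f_0\le er^2\int\psi\le\int\psi.
\]
By \eqref{eqn:ellbound}, $\|\psi\|_{L^1}\lesssim b$. Elliptic regularity in the shell $r/2<|x|<r$ now gives $|\nabla\psi|\lesssim b$ on $\partial B(0,r)$. Since $q(\psi,v)-e\ip\psi v=\int_{\partial B(0,r)}v\,\partial_\nu\psi$, we obtain \eqref{eqn:respsi}.

By Sobolev's inequality, $\|\tilde\psi\|_{L^{2d/(d-1)}}\lesssim1$. Interpolating with the $L^1$ bound gives
\[
\|\psi\|_{L^2(\R^d\setminus B)}\lesssim b^{1/(d+1)}\lesssim\eps^{1/3},
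\]
and H\"older's inequality gives $\|\tilde\psi\|_{L^2(B)}\lesssim\eps^{1/2}$. On $B$, the non-negative function $\psi$ is within $\cO(\eps)$ of its mean in $L^2$. This proves \eqref{eqn:conc}.

It also shows that the mean of $\psi-\tilde\psi$ over $B$ is $g=b_i^{-1}(1+\cO(\eps^{1/3}))$. Write $[\psi]=g+g_0$. The function $g_0$ is even, and
\[
\|g_0\|_{L^1(\partial B)}\le C\|\nabla(\psi-\tilde\psi)\|_{L^1(B)}\lesssim b.
\]
Now $\partial_\nu f=\nu\cdot\nabla f(0)+\cO(\eps\|f\|_{C^2})$, and the first term is odd. Therefore $\ell(f,\psi)=g\int_B\Delta f+\cO(\eps b\|f\|_{C^2})$, which gives \eqref{eqn:coupling}.
\end{proof}

Assume from now on that all $e_i\in[h/2,2/h]$. Let $\phi_k$ be orthonormal eigenfunctions of $K$ for all the eigenvalues $a_k\le h^{-2}$. Their $C^4$ norms on $B(x_i,3r)$ are $\lesssim1$. Testing their equations with $\tilde v$ gives
\begin{equation}\label{eqn:resphi}
q(\phi_k,v)-a_k\ip{\phi_k}v=\sum_i\ell_i(\phi_k,v)=\cO(b\|v\|_q),\qquad v\in H^1(\Omega_{K'}).
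\end{equation}
Define
\begin{equation}\label{eqn:matrix}
\sM=\begin{pmatrix}\diag(a_k)&\sC\\\sC^T&\diag(e_i)\end{pmatrix},\qquad\sC_{ki}=-b_ia_k\phi_k(x_i).
\end{equation}
Let $\mu_1\le\mu_2\le\dots$ be its eigenvalues, with $\mu_j=\infty$ when $j$ exceeds its size.

\begin{prop}[The effective matrix]\label{prop:matrix}
For all $j$,
\begin{equation}\label{eqn:compare}
\big|\min(\lambda_j(K'),3/h)-\min(\mu_j,3/h)\big|\lesssim\eta.
\end{equation}
Let $u$ be a normalised eigenfunction of $K'$ with eigenvalue $\lambda\le3/h$. Suppose that $|\lambda-a_k|<h/4$ for at most one $k$, and $|\lambda-e_i|<h/4$ for at most one $i$. Then, for these indices,
\begin{equation}\label{eqn:decomp}
u=c\phi_k+y\psi_i+w,\qquad\|w\|_q\lesssim b,\qquad c^2+y^2=1+\cO(b),
\end{equation}
where $c=0$ if there is no such $k$, and $y=0$ if there is no such $i$. If both exist, then
\begin{equation}\label{eqn:row}
(\lambda-a_k)c=\sC_{ki}y+\cO(\eta).
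\end{equation}
\end{prop}
\begin{proof}
Let $Z$ be the span of all the $\phi_k$ and $\psi_i$. By \eqref{eqn:conc}, their Gram matrix is $I+\cO(b)$.

We first bound $q$ from below on functions $v$ which are $L^2$-orthogonal to $Z$. Orthogonality to $\psi_i$, together with \eqref{eqn:conc} and Poincar\'e's inequality, gives $\|v\|_{L^2(B_i)}\lesssim\eps^{1/3}\|v\|_q$. The inequalities of Sobolev and H\"older give the same bound for $\tilde v$. Hence $\|v-\tilde v\|\lesssim\eps^{1/3}\|v\|_q$. Moreover $q(\tilde v)\le Cq(v)$ by \eqref{eqn:fill}. Expanding $\tilde v$ in the eigenfunctions of $K$,
\[
\|\tilde v\|^2\le\sum_k\ip{\tilde v-v}{\phi_k}^2+h^2q(\tilde v)\le\cO(\eps^{2/3})\|v\|_q^2+Ch^2q(v).
\]
It follows that $q(v)\ge10h^{-1}\|v\|^2$.

For $z\in Z$, the bounds \eqref{eqn:respsi} and \eqref{eqn:resphi} give $|q(z,v)|\lesssim b\|z\|\|v\|_q$. Thus
\[
q(z+v)\ge q(z)-\cO(b^2)\|z\|^2+\tfrac12q(v).
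\]
By the min--max principle, the eigenvalues of $K'$ and of $q|_Z$, truncated at $3/h$, differ by $\cO(b^2)$.

To compute $q|_Z$, replace $\psi_i$ by $\psi_i'=\psi_i-\sum_k\ip{\phi_k}{\psi_i}\phi_k$. Then $\ip{\phi_k}{\psi_i'}=0$, and
\[
\ip{\psi_i'}{\psi_j'}=\delta_{ij}+\cO(b^2),\qquad q(\psi_i',\psi_j')=e_i\delta_{ij}+\cO(b^2).
\]
By \eqref{eqn:resphi} and \eqref{eqn:coupling}, $q(\phi_k,\psi_i')=\ell_i(\phi_k,\psi_i)=\sC_{ki}+\cO(\eta)$. This proves \eqref{eqn:compare}.

Write $u=z+v$ with $z\in Z$ and $v\perp Z$. Testing its equation with $v$ gives $q(v)-\lambda\|v\|^2=-q(z,v)$, so $\|v\|_q\lesssim b$. By \eqref{eqn:respsi} and \eqref{eqn:resphi}, all the numbers $(\lambda-a_k)\ip{\phi_k}u$ and $(\lambda-e_i)\ip{\psi_i}u$ are $\cO(b)$. This gives \eqref{eqn:decomp}, with $c=\ip{\phi_k}u$ and $y=\ip{\psi_i}u$ for the indices in question.

Finally, $(\lambda-a_k)c=\sum_j\ell_j(\phi_k,u)$. Since $\phi_k$ has no jump across the new spheres, this equals $y\ell_i(\phi_k,\psi_i)+\cO(b^2)$, which is \eqref{eqn:row}.
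\end{proof}

\begin{lem}[Derivatives]\label{lem:derivatives}
In the situation of \eqref{eqn:decomp}, suppose that $\lambda$ is simple and within $\cO(b)$ of whichever of $a_k$ and $e_i$ are present. Let $\tau$ be a parameter of $K$. Let $s_j$ be the logarithm of the radius of $F_j$, and $p_j$ the $l$-th coordinate of its centre. Then
\begin{align}
\partial_\tau\lambda&=c^2\partial_\tau a_k+\cO(b),\label{eqn:dtau}\\
\partial_{s_j}\lambda&=-2\lambda y^2\delta_{ij}+\cO(b),\label{eqn:ds}\\
\partial_{p_j}\lambda&=-2cy\,b_ia_k\,\partial_l\phi_k(x_i)\,\delta_{ij}+\cO(\eta).\label{eqn:dp}
\end{align}
\end{lem}
\begin{proof}
Write $\phi=\phi_k$ and $a=a_k$. For \eqref{eqn:dtau}, use \eqref{eqn:hadamard} with a field supported within $\rho/2$ of the old sphere, where $u=c\phi+w$.

For the other two formulae, take $X$ supported in $B(x_j,2r)$, with $C^2$ norm $\lesssim1$. There $\phi$ is a smooth solution of $-\Delta\phi=a\phi$, so $D^a_X(\phi,\phi)=0$. Thus
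\begin{equation}\label{eqn:I}
D_X^\lambda(\phi,\phi)=-(\lambda-a)I,\qquad I=\int\phi^2\dv X.
\end{equation}
For \eqref{eqn:ds}, let $X=x-x_j$ on $B(x_j,r)$. Then $D^\lambda_X(\psi_j,\cdot)=(d-2)q(\psi_j,\cdot)-d\lambda\ip{\psi_j}\cdot$. If $j=i$, this gives $D_X^\lambda(\psi_i,\psi_i)=-2\lambda+\cO(b)$. All other terms in $D^\lambda_X(u,u)$ are $\cO(b)$.

For \eqref{eqn:dp}, let $X$ be the $l$-th coordinate vector on $B(x_j,r)$. On the support of $DX$ we have $u-c\phi=w$, so
\begin{equation}\label{eqn:expand}
D^\lambda_X(u,u)=2cD^\lambda_X(\phi,u)-c^2D^\lambda_X(\phi,\phi)+\cO(b^2).
\end{equation}
This settles the case $c=0$. Otherwise, let $\Phi_t=\mathrm{id}+tX$, which translates $F_j$. Apply the identity in \eqref{eqn:resphi} to the translated configuration with $v=u\circ\Phi_t^{-1}$. Changing variables and differentiating at $t=0$, we get
\[
D^a_X(\phi,u)+q(X\cdot\nabla\phi,u)-a\ip{X\cdot\nabla\phi}u=\ell_j(\partial_l\phi,u).
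\]
Using the equation for $u$, and then \eqref{eqn:decomp}, \eqref{eqn:conc} and $\lambda-a=\cO(b)$,
\[
D^\lambda_X(\phi,u)=\ell_j(\partial_l\phi,u)-(\lambda-a)\ip{\dv(\phi X)}u
=\ell_j(\partial_l\phi,u)-\tfrac12(\lambda-a)cI+\cO(b^2).
\]
Substitute this and \eqref{eqn:I} into \eqref{eqn:expand}. The terms containing $I$ cancel, leaving
\[
2c\,\ell_j(\partial_l\phi,u)+\cO(b^2)=2cy\,\delta_{ij}\,\ell_i(\partial_l\phi,\psi_i)+\cO(b^2).
\]
Now apply \eqref{eqn:coupling} with $f=\partial_l\phi$.
\end{proof}

\subsection{Separating and moving eigenvalues}
In both proofs below, the bound $\lesssim1$ on the number of new resonators and the estimates obtained for the parameters show that, for $M_0$ large, the result is an $h$-refinement. We also use the following elementary fact. Suppose that one diagonal block of a symmetric matrix has spectrum at distance $\gtrsim1$ from the spectrum of the complementary block. Then off-block entries of size $\cO(b)$ move its eigenvalues by $\cO(b^2)$.

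\begin{proof}[Proof of Proposition~\ref{prop:separate}]
By Lemma~\ref{lem:layer}, we can choose $\Lambda'\in[1/(2h),1/h]$ at distance $\gtrsim1$ from the spectrum of $K$. Let $\mathcal I=\{k:\Lambda<a_k\le\Lambda'\}$, and assign distinct colours to the elements of $\mathcal I$. For each $k\in\mathcal I$, place a resonator of radius $\eps$ at every site of that colour. Choose their frequencies independently and uniformly in $[a_k-b,a_k+b]$, using Lemma~\ref{lem:one}. The block $\sC$ of \eqref{eqn:matrix} does not depend on these choices.

The eigenvalues of $\sM$ differ by $\cO(b)$ from its ordered diagonal entries. Call those which correspond to $a_k$, $k\in\mathcal I$, and to the $e_i$, the \emph{new} eigenvalues. Put $\delta=b\eps^{1/6}$. We claim that, with positive probability, the new eigenvalues are more than $\delta$ apart.

If they are not, two of them lie in $[E-\delta,E+\delta]$ for some $E\in\delta\Z$ within $\cO(b)$ of some $a_k$, $k\in\mathcal I$. There are $\lesssim b/\delta$ such values of $E$. Fix one, and let $(c,y)$ be a unit vector in the spectral subspace of $\sM$ for this interval, so that $|(\sM-E)(c,y)|\le\delta$.

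The first block of rows gives $|a_j-E||c_j|\lesssim b$ for all $j$. Put
\[
u=\sum_{|a_j-E|\le\sqrt b}a_jc_j\phi_j.
\]
Then $|c|\lesssim\|u\|+\sqrt b$. By Lemma~\ref{lem:observe}, there is a site $x_i$ of the colour of $k$ with $\|u\|\lesssim|u(x_i)|$. The corresponding row reads
\[
(e_i-E)y_i-b\sum_ja_jc_j\phi_j(x_i)=\cO(\delta).
\]
Since $e_i-E=\cO(b)$, we obtain $|u(x_i)|\lesssim|y_i|+\sqrt b+\delta/b$. Altogether $1\lesssim|y|+\eps^{1/6}$, and therefore
\begin{equation}\label{eqn:weight}
|y|\gtrsim1.
\end{equation}

Let $P$ be the spectral projection of $\sM$ for the interval, and let $Q$ be the projection onto the $y$-coordinates. We have $\operatorname{Im}(\sM-E-\mathrm i\delta)^{-1}\ge P/(2\delta)$. The matrices $QPQ$ and $PQP$ have the same non-zero eigenvalues. So, if $P$ has rank at least two, \eqref{eqn:weight} shows that the non-negative matrix $Q\operatorname{Im}(\sM-E-\mathrm i\delta)^{-1}Q$ has two eigenvalues $\gtrsim\delta^{-1}$. The sum of its principal $2\times2$ minors is then $\gtrsim\delta^{-2}$.

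By Proposition~\ref{prop:minami}, this sum has expectation $\lesssim b^{-2}$. The probability that $P$ has rank at least two is thus $\lesssim\delta^2/b^2$. Summing over $E$ gives a total probability $\lesssim\delta/b=\eps^{1/6}$, which proves the claim.

Fix a good choice of frequencies. By \eqref{eqn:compare}, the corresponding eigenvalues of the enlarged configuration are at least $\delta-\cO(\eta)$ apart. The installed eigenvalues are at distance at least $h/2$ from all other diagonal entries of $\sM$, so they have moved by $\cO(\eta)$.

To restore them, vary the controls of $K$ by $\tau$, with $|\tau|\le b$, keeping the new resonators fixed. Apply \eqref{eqn:dtau} with $K(\tau)$ in place of $K$. Together with Section~\ref{ssec:standard}, it shows that the Jacobian of the installed eigenvalues is $J+\cO(b)$ throughout. By \eqref{eqn:ift}, some $\tau=\cO(\eta)$ restores them exactly, and the Jacobian there has inverse of norm $\lesssim1$.

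This motion is realised by a diffeomorphism supported within $\rho/2$ of the old spheres. It therefore changes each eigenvalue below $3/h$ by $\cO(\eta)$, with an exponent independent of $M_0$. Since $\eta=\delta\eps^{1/6}$, the new eigenvalues remain at least $\delta/2$ apart. They lie in $(\Lambda+h/2,\Lambda']$. All remaining positive eigenvalues that are not installed exceed $\Lambda'$ by an amount $\gtrsim1$. We now fix $M_0$, and take $M_1$ sufficiently large in terms of it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:steer}]
Let $T$ be the installed set, and let $T'$ consist of the additional points of $\cT\cap(0,\Lambda]$ specified in the statement. There are at most $h^{-2}$ of them. For each $t\in T'$, place at a site a resonator of radius $\eps$ and frequency $t$.

Next, let $a=a_k\in(\Lambda,\Lambda']$. By Lemma~\ref{lem:observe}, there are a site $x_k$ and a direction $l=l(k)$ with
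\[
|\phi_k(x_k)|\gtrsim1,\qquad|\partial_l\phi_k(x_k)|\gtrsim1.
\]
Using different colours, we make all the chosen sites distinct. Put $g=ba|\phi_k(x_k)|$, so that $b\lesssim g\lesssim b$. If $M_2$ is large in terms of $M_0$, we can choose
\[
t^+\in\cT\cap[a+g,a+2g],\qquad t^-\in\cT\cap[a-2g,a-g].
\]
Place at $x_k$ a resonator whose frequency $e_k$ and radius $\eps_k\in[\eps,2\eps]$ are determined by
\[
e_k=t^++t^--a,\qquad\sC_{kk}^2=(t^+-a)(a-t^-).
\]
Then $g\le|\sC_{kk}|\le2g$, and the block $\left(\begin{smallmatrix}a&\sC_{kk}\\\sC_{kk}&e_k\end{smallmatrix}\right)$ has eigenvalues $t^\pm$. Its unit eigenvectors $(c_\pm,y_\pm)$ satisfy $|y_\pm/c_\pm|=|t^\pm-a|/|\sC_{kk}|\in[\frac12,2]$.

As controls we take the old controls, the logarithms of the radii of all new resonators, and the $l(k)$-th coordinate of each $x_k$. Denote their increments by $\tau$, $s$ and $p$, and use the normalised variables
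\[
\xi=(\tau,s,bp),\qquad|\xi|\le R=b\eps^{1/6}.
\]
On this set, every frequency changes by $\cO(R)$. Indeed, frequencies are invariant under translation, and dilation of $F_i$ is realised by a diffeomorphism of $B(x_i,r)$ which is within $\cO(|s_i|)$ of the identity in $C^1$. For $a_k\le\Lambda'$, Section~\ref{ssec:standard} and interior estimates show that $a_k$, $\partial_\tau a_k$, and the $C^2$ restriction of $\phi_k$ near the new resonators also change by $\cO(R)$. Since $|p|\le\eps^{1/6}$, the same is true of $\sC_{kk}$.

The $2\times2$ blocks above, and the $1\times1$ blocks belonging to $T\cup T'$, have spectra at distance at least $h/2$ from each other and from the rest of the diagonal of $\sM$. Let $\mathbf t$ be the list consisting of $T$, $T'$ and all the $t^\pm$. By \eqref{eqn:compare}, the positive eigenvalues of the enlarged configuration below $\Lambda'+3h/4$ form a list $G(\xi)$ with
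\[
G(\xi)=\mathbf t+\cO(R),\qquad G(0)=\mathbf t+\cO(\eta).
\]
The entries of $\mathbf t$ are $\gtrsim b$ apart, so these eigenvalues are simple and $G$ is smooth.

For the eigenvalue near $t^\pm$, equations \eqref{eqn:decomp} and \eqref{eqn:row} show that $(c,y)$ equals $(c_\pm,y_\pm)+\cO(\eps^{1/6})$, up to sign. Lemma~\ref{lem:derivatives} now gives
\[
DG(\xi)=J_0+\cO(\eps^{1/6}),
\]
where $J_0$ is a constant block lower triangular matrix with entries $\lesssim1$. Its diagonal blocks are the old Jacobian $J$, the numbers $-2t$ for $t\in T'$, and the matrices
\[
\begin{pmatrix}-2ay_+^2&2c_+y_+\gamma_k\\-2ay_-^2&2c_-y_-\gamma_k\end{pmatrix},\qquad\gamma_k=-\frac{b_k}b\,a\,\partial_l\phi_k(x_k).
\]
By orthogonality, $y_-^2=c_+^2$ and $c_-y_-=-c_+y_+$. The determinant of this matrix therefore has absolute value $4a|\gamma_kc_+y_+|\gtrsim1$. Hence $\|J_0^{-1}\|\lesssim1$.

Since $\eta=R\eps^{1/6}$, we may apply \eqref{eqn:ift}. It gives $\xi=\cO(\eta)$ with $G(\xi)=\mathbf t$ exactly. In the unnormalised variables $(\tau,s,p)$, the Jacobian at this point has inverse of norm $\lesssim1/b$. We now fix $M_0$, and take $M_2$ and $M_3$ sufficiently large in terms of it.
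\end{proof}

\subsection{Attaining the spectrum in the limit}
\begin{proof}[Proof of Theorem~\ref{thm:robin}]
\emph{The iteration.} Put $A=M_1^2M_2M_3$. For $h_0$ small, the empty configuration $K_0$ is tuned up to $\lambda_*/2$ at scale $h_0$. Applying Propositions~\ref{prop:separate} and~\ref{prop:steer} alternately, we obtain configurations $K_n$ at scales
\[
h_{2j+1}=h_{2j}^{M_1},\qquad h_{2j+2}=h_{2j+1}^{M_3}.
\]
We must check the hypothesis on $\cT$ in Proposition~\ref{prop:steer}. At its first use, it follows from \eqref{eqn:dense} if $c_0(\lambda_*/2)^{-A}\le h_0^{M_1M_2}$. At its use on $K_{2j+3}$, we have $\Lambda\ge1/(2h_{2j})$, and the required length is $h_{2j+3}^{M_2}=h_{2j}^A$. So it suffices that also $c_0\le2^{-A}$.

Since $\Lambda\to\infty$ and $h_n\to0$, every point of $\cT$ is eventually installed. Consequently, for each $j$ and all large $n$, $\lambda_j(K_n)$ is exactly the $j$-th point of the desired spectrum.

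\emph{The limiting set.} The parameters of a resonator of $K_n$ change by at most $2h_n^{10}$ in all later steps together. Let $K_n^*$ be $K_n$ with every resonator in its limiting position. These configurations increase with $n$. By \eqref{eqn:move}, $\lambda_j(K_n^*)$ converges to the $j$-th point of the desired spectrum. Let $K$ be the closure of $\bigcup_nK_n^*$ in $\Omega_0$, and let $\Omega=\Omega_0\setminus K$. From now on, centres and radii refer to the limiting positions.

Put $Z_n=\partial\Omega_0\cup K_n^*$. By Definition~\ref{dfn:refine}, a resonator first appearing in $K_{n+1}$ has its centre within $3h_n^3$ of $Z_n$. Its ball $B(x_i,5\eps_i)$ misses $\partial\Omega_0$, the earlier spheres, and the corresponding balls of the same generation. By induction, the ball $B(x_i,5\eps_i)$ of any resonator not in $K_n$ lies within $5h_n^3$ of $Z_n$.

A resonator of $K_n^*$ has radius at least $h_n/2$. Applying the last statement to the generation in which a resonator appears, we see that no later ball meets its shell $\frac32\eps_i\le|x-x_i|\le4\eps_i$. In particular, the annulus
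\[
N_i=\{2\eps_i<|x-x_i|<3\eps_i\}
\]
lies in $\Omega$, and any two of the balls $B_i^*=B(x_i,3\eps_i)$ are disjoint or nested.

Let $\mathcal B_n$ be the family of maximal balls $B_i^*$ among the resonators not in $K_n$. Consider a ball of $\mathcal B_n$ first appearing in $K_{m+1}$. Its centre is within $3h_m^3$ of $Z_m$, and by maximality it is within that distance of $Z_n$. Hence $\mathcal B_n$ is locally finite in $\Omega_0\setminus K_n^*$, and
\[
K\subset K_n^*\cup\bigcup_{\mathcal B_n}\overline{B(x_i,2\eps_i)},\qquad\sum_{\mathcal B_n}\eps_i^{d-1}\le Ch_n.
\]
It follows that $\mathcal H^{d-1}(K\setminus\bigcup_nK_n^*)=0$, and so $\mathcal H^{d-1}(K)\le Ch_0$. Also, $K$ lies within $5h_0^3$ of $\partial\Omega_0$. Both bounds are less than $\kappa$ when $h_0$ is small.

\emph{The limiting form.} For $u\in H^1(\Omega)$, define $E_nu$ to be $u$ outside the balls of $\mathcal B_n$, and $m_i+\chi_i(u-m_i)$ on each such ball. Here $m_i$ is the mean of $u$ over $N_i$, and $\chi_i$ is a scaled cut-off which vanishes near $\overline{B(x_i,2\eps_i)}$ and equals $1$ near $\partial B_i^*$. Poincar\'e's inequality gives $\|E_nu\|_{H^1(B_i^*)}\le C\|u\|_{H^1(N_i)}$. By local finiteness, $E_nu\in H^1(\Omega_0\setminus K_n^*)$. Moreover,
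\[
\|E_nu-u\|_{H^1(\Omega)}\le C\|u\|_{H^1(\Omega\cap\bigcup\mathcal B_n)}\longrightarrow0,
\]
since the volume of $\bigcup\mathcal B_n$ tends to zero. Thus the increasing union of the spaces $H^1(\Omega_0\setminus K_n^*)$ is dense in $H^1(\Omega)$.

The trace of $E_0u\in H^1(\Omega_0)$ on $\partial\Omega_0$ depends continuously on $u\in H^1(\Omega)$. For $u\in H^1(\Omega_0\setminus K_n^*)$ it is the usual trace of $u$, because $u-E_0u$ is a convergent sum of functions supported away from $\partial\Omega_0$. So the trace extends uniquely to a bounded operator on $H^1(\Omega)$, and $q$ is a closed form on this space.

By density, the $j$-th min--max value of $q$ is $\lim_n\lambda_j(K_n^*)$. These values tend to infinity. The resolvent is therefore compact, and the spectrum is as claimed.

Finally, $\Omega_0\setminus\bigcup_{\mathcal B_0}\overline{B(x_i,2\eps_i)}$ is a connected subset of $\Omega$, since a path can be diverted through the annuli $N_i$. Any other component of $\Omega$ would lie in one of these balls. Its indicator function would be a non-constant null vector of $q$, contrary to the spectrum just found. Hence $\Omega$ is connected.
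\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neumann}]
Let $\Omega_0$ be the unit ball, $\sigma=0$ and $\kappa=1$. For small $s>0$, put $\cT=\{s^2t_k:k\ge1\}$. By \eqref{eqn:gaps}, every $\lambda\ge\lambda_*/2$ is followed by a point of $\cT$ within distance $Cs^{2+2A}\lambda^{-A}$. So \eqref{eqn:dense} holds for all sufficiently small $s$. If $\Omega$ is given by Theorem~\ref{thm:robin}, then $s\Omega$ has Neumann spectrum $t_0,t_1,\dots$ and volume $s^d|\Omega_0|$.
\end{proof}

\section{Flexibility of isospectral domains}\label{sec:iso}
\begin{proof}[Proof of Corollary~\ref{cor:two}]
The set $\cT=\{s\log k:k\ge2\}$ has gaps at most $Cse^{-\lambda/s}$ near $\lambda$. For small $s$, it satisfies \eqref{eqn:dense} for all the finitely many given problems. Apply Theorem~\ref{thm:robin} to each of them.
\end{proof}

For Corollary~\ref{cor:examples} we need a bound on the gaps in the spectra of boxes and oscillators. It follows from an averaged form of the method of Davenport and Heilbronn \cite{dh}. In this section, $O$ and $o$ have their usual meanings.

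\begin{lem}[Gaps of generic diagonal forms]\label{lem:dh}
Let $\gamma\in\{1,2\}$, $A>0$ and $n\ge10A+15$. For almost every $w\in(0,\infty)^n$, the numbers $\sum_jw_jk_j^\gamma$, $k\in\Z_{\ge0}^n$, are distinct, and their increasing enumeration satisfies \eqref{eqn:gaps}.
\end{lem}
\begin{proof}
The numbers are distinct when the $w_j$ are rationally independent. Fix $L>1$, and let $w$ be uniformly distributed in $[1/L,L]^n$. Choose $0\le\beta\in C_c^\infty(0,\infty)$ positive on a sufficiently large interval. Then the continuous density $p_w$ of $\sum_jw_jx_j^\gamma$ under $\prod_j\beta(x_j)\,dx$ is positive on $[1,4]$. Choose also $0\le g\in C_c^\infty(-1,1)$ with integral $1$.

Let $N$ be a power of $2$, and put $Y=N^{\gamma A}$ and $S(t)=\sum_k\beta(k/N)e^{\mathrm itk^\gamma}$. For $\lambda\in[N^\gamma,4N^\gamma]$,
\begin{equation}\label{eqn:circle}
\sum_{k}Yg\Big(Y\big(\textstyle\sum_jw_jk_j^\gamma-\lambda\big)\Big)\displaystyle\prod_j\beta(k_j/N)
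=\frac1{2\pi}\int\hat g(t/Y)e^{-\mathrm it\lambda}\prod_jS(w_jt)\,dt.
\end{equation}
For $|t|\le N^{1/2-\gamma}$, Poisson summation gives $S(w_jt)=NI(N^\gamma w_jt)+O(N^{-1})$, where $I(s)=\int\beta(x)e^{\mathrm isx^\gamma}dx$ is a Schwartz function. This range contributes $N^{n-\gamma}(p_w(\lambda/N^\gamma)+o(1))$, uniformly in $\lambda$.

For $|t|>N^{1/2-\gamma}$, expanding the square gives
\[
\mathbb E|S(w_jt)|^2\le C\big(N+|t|^{-1}N^{2-\gamma}\log N\big)\le CN^{8/5}.
\]
By independence, the integral of the absolute value of the integrand over this range has expectation at most $CYN^{4n/5}\le CN^{n-\gamma-1}$. That integral does not depend on $\lambda$. Summing over dyadic $N$, we see that it is almost surely $o(N^{n-\gamma})$.

Almost surely, then, \eqref{eqn:circle} is positive for all large $N$ and all $\lambda\in[N^\gamma,4N^\gamma]$. Every large $\lambda$ is therefore within $O(\lambda^{-A})$ of one of the numbers $\sum_jw_jk_j^\gamma$.
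\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
The eigenvalues in (i) are $\sum_jw_jk_j^2$, and those in (ii) are $\sum_jw_jk_j$, with $k\in\Z^n_{\ge0}$. Both claims follow from Lemma~\ref{lem:dh} and Theorem~\ref{thm:neumann} with $d=2$.

The sequence $t_k=\log(k+1)$ satisfies \eqref{eqn:gaps} for every $A$. In each dimension, it is thus the Neumann spectrum of domains of every sufficiently small volume. Their heat trace is $\sum_{k\ge1}k^{-t}=\zeta(t)$.
\end{proof}

\end{document}
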